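\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Griff}{\mathrm{Griff}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}

\title[Infinite torsion in Griffiths groups of products of curves]
{Infinite torsion in the Griffiths groups of products of curves,
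abelian varieties and hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n\geq 2$, the Griffiths group of a product of six
complex curves can contain infinitely many independent classes of order $n$. We
deduce the same for abelian varieties and for smooth hypersurfaces in
$\PP^{17}$. This answers Schoen's finiteness question for these three families
of varieties, whose cohomology is torsion-free. The classes come from an explicit
$n$-torsion cycle on the cube of a cyclic cover of the line. We detect them with
an invariant of algebraic equivalence built from intersection numbers on
semi-stable models.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, and let $E$ be
an elliptic curve over $k((\pi))$. Suppose that the special fiber of its minimal
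regular model is a cycle of $N\geq 3$ rational curves $C_0,\dots,C_{N-1}$, with
the origin $o$ reducing to $C_0$. Fix a smooth projective variety $B$ over $k$.
Given a cycle $Z$ of dimension $r$ on $E\times B$, intersect its closure with
$C_h\times B$ and project to $B$. This gives classes $Z_h\in \CH_r(B)$, and the map
\begin{equation}\label{eq:elliptic}
Z\ \longmapsto\ \sum_h Z_h\otimes h\ \in\ \CH_r(B)\otimes \Z/N\Z
\end{equation}
respects rational equivalence. If $p$ is a point of order $n$ which reduces to
$C_{N/n}$, then $(p-o)\times z$ is sent to $z\otimes N/n$. In this way
non-divisible cycles on $B$ give torsion cycles on $E\times B$, as in Schoen's
exterior product theorem~\cite{Sch00}. These torsion cycles are algebraically
trivial, and \eqref{eq:elliptic} does not respect algebraic equivalence. We will
see that on a product of three curves there is an analogue of
\eqref{eq:elliptic} which does.

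\medskip

For a smooth projective variety $Y$, write $A_r(Y)$ and $A^i(Y)$ for the groups
of cycles of dimension $r$ and of codimension $i$ modulo algebraic equivalence.
Over $\C$, the Griffiths group $\Griff^i(Y)$ is the kernel of
$A^i(Y)\to H^{2i}(Y,\Z)$. Schoen~\cite{Sch92} discovered that it can have
torsion, and raised the question of whether this torsion is always finite. In
codimension two, the $n$-torsion is finite for every $n$, by Merkurjev and
Suslin~\cite{MS}. Schreieder~\cite{Schreieder} found fivefolds with infinite
$2$-torsion in $\Griff^3$, and Alexandrou~\cite{Alexandrou} extended this to
every order $n$.

Their varieties are products of a Jacobian with a surface $S$ which has torsion
in its N\'eron--Severi group. The torsion in the cohomology of $S$ supplies both
the cycles and the Brauer class which detects them. To our knowledge, Schoen's
question has remained open for varieties with torsion-free cohomology, and in
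particular for products of curves, abelian varieties and hypersurfaces. The
present paper settles these three cases.

\subsection{Definition of the cycle $\tau$}
Let $C$ be a smooth projective curve with an automorphism $\sigma$ of order
$n\geq 2$, such that $C/\langle\sigma\rangle\simeq\PP^1$ and $\sigma$ fixes a
point $o$. For a non-empty $S\subseteq\{1,2,3\}$, let $\Delta_S\subset C^3$ be
the curve of points whose coordinates in $S$ agree and whose other coordinates
are $o$. The modified diagonal of Gross and Schoen~\cite{GS} is
$\Delta=\sum_S(-1)^{3-|S|}\Delta_S$. For $a,b,c\in\Z/n\Z$, put
$\Delta_{a,b,c}=(\sigma^a\times\sigma^b\times\sigma^c)_*\Delta$.

\begin{defi}
We set $\ \tau:=\sum_{0\leq c<b<n}\Delta_{0,b,c}\ \in\CH_1(C^3)$.
\end{defi}

This class satisfies $n\tau=0$, see Lemma~\ref{lem:torsion}. For $n=2$ it is
$-\Delta$, which Gross and Schoen showed to be torsion. We will use the curves
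\begin{equation}\label{eq:curve}
y^n=\Bigl(1-\frac tx\Bigr)\prod_{j=1}^{2n-1}\Bigl(1-\frac{t^n}{(x-j)^n}\Bigr),
\qquad \sigma(x,y)=(x,\zeta y),\qquad o=(t,0),
\end{equation}
where $\zeta$ is a primitive $n$-th root of unity and $t$ is a parameter. For
$n=2$ we will also use the elliptic curves
\begin{equation}\label{eq:legendre}
y^2=x(x-1)(x-t),\qquad \sigma=-1,\qquad o=\text{the origin}.
\end{equation}

\subsection{Statement of the main results}
Our main result is Theorem~\ref{thm:main}. It is deduced from the exterior
product Theorem~\ref{thm:product}, which in turn rests on the invariant of
Theorem~\ref{thm:invariant}.

\subsubsection{Infinite torsion}
Write $(\Z/n\Z)^{\oplus\infty}$ for a countably infinite direct sum.

\begin{thm}\label{thm:main}
For every $n\geq 2$, the group $(\Z/n\Z)^{\oplus\infty}$ embeds in
\begin{enumerate}
\item $\Griff^4(X)$, for some product $X$ of six smooth projective complex curves;
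\item $\Griff^4(A)$, for some complex abelian variety $A$;
\item $\Griff^9(H)$, for some smooth complex hypersurface $H\subset\PP^{17}$.
\end{enumerate}
For $n=2$, one can take for $X=A$ a product of six elliptic curves, and for $H$
a cubic.
\end{thm}

The varieties are explicit. We have $X=C^3\times B$ and
$A=\mathrm{Jac}(C)^3\times B$, where $B$ is a product of three very general
elliptic curves. The equation of $H$ is a sum of six ternary forms in disjoint
sets of variables. All the classes we construct have trivial Abel--Jacobi
invariant. We do not decide whether the full torsion subgroup of $\Griff^2$ can be
infinite.

\subsubsection{Exterior products}
As in~\cite{Sch00,Schreieder,Alexandrou}, we multiply a torsion cycle on a
degenerating variety by cycles on a constant variety.

\begin{thm}\label{thm:product}
Let $B$ be a smooth projective complex variety, defined over a countable
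algebraically closed subfield $k\subset\C$, and let $t\in\C\setminus k$. Let $C$
be the curve \eqref{eq:curve}, or the curve \eqref{eq:legendre} if $n=2$. If
$z\in A_r(B)$ and $\tau\times z=0$ in $A_{r+1}(C^3\times B)$, then
\[z\in nA_r(B)+A_r(B)_\tors.\]
\end{thm}

Taking for $B$ a point, we get torsion of every order in codimension two.

\begin{cor}
For transcendental $t$, the class of $\tau$ in $\Griff^2(C^3)$ has order exactly $n$.
\end{cor}

To pass from Theorem~\ref{thm:product} to Theorem~\ref{thm:main}, we need a
variety $B$ with many non-divisible cycles. Totaro~\cite{Totaro} proved that very
general principally polarized abelian threefolds have infinite Chow groups modulo
every prime. We use the analogous theorem of Diaz~\cite{Diaz} for products of
elliptic curves.

\subsubsection{An invariant of algebraic equivalence}
Let $C_1,C_2,C_3$ be curves over $K=k((\pi))$, with models in the sense of
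Definition~\ref{def:model}, and put $X=C_1\times C_2\times C_3$. Suppose that the
dual graph of each model is given a harmonic map with integer slopes to a circle
of length $N$. The Gross--Schoen model of $X$ has components $X_\bv$ indexed by
the vertices of a triangulation of the product of the three graphs. In
Section~\ref{sec:basic} we attach to each edge $\{\bu,\bv\}$ of this triangulation
a weight $\omega(\bu,\bv)\in\Q/N^2\Z$.

Let $B$ be a smooth projective variety over $k$. For a cycle $Z$ of dimension
$r+1$ on $X\times B$, with closure $\cZ$, set
\begin{equation}\label{eq:Phi}
\Phi(Z):=\sum_{\{\bu,\bv\}}[X_\bu X_\bv]_\cZ\otimes\omega(\bu,\bv)\ \in\
A_r(B)\otimes\Q/N^2\Z,
\end{equation}
where $[X_\bu X_\bv]_\cZ$ is the projection to $B$ of the intersection of $\cZ$
with $X_\bu$ and $X_\bv$.

\begin{thm}\label{thm:invariant}
Formula \eqref{eq:Phi} defines a homomorphism on $\CH_{r+1}(X\times B)$.
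Moreover, if $D$ is a curve over $K$ which has a model, and if
$W\in\CH_{r+2}(D\times X\times B)$, then $\Phi(W_p)$ does not depend on the point
$p\in D(K)$.
\end{thm}

When $B$ is a point, $\Phi$ is a version of the period of the determinantal form,
which Zharkov~\cite{Zharkov} introduced to obstruct algebraic equivalence of
tropical cycles; see also~\cite{Ritter}. Related tropical Ceresa classes are
studied in~\cite{CEL,ACM}. Shnidman and Sweeting~\cite{SS} connect such classes
to the $\ell$-adic Abel--Jacobi image of $\Delta$, by means of a semi-stable model
of $C^3$, and obtain lower bounds for its torsion order. The Abel--Jacobi map does
not see our cycles. We therefore need the coefficient group $A_r(B)$, and we argue
directly with cycles.

\subsection{Organization of the paper}
Section~\ref{sec:basic} sets up the models, the intersection numbers and the
weights. Theorem~\ref{thm:invariant} is proved in Section~\ref{sec:invariant}. In
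Section~\ref{sec:cyclic} we evaluate $\Phi$ on $\tau\times z$ and obtain
Theorem~\ref{thm:product}. Section~\ref{sec:main} contains the proof of
Theorem~\ref{thm:main}.

\section{Basic definitions and properties}\label{sec:basic}

In this section and the next, $k$ is algebraically closed of characteristic zero,
$R=k[[\pi]]$ and $K=k((\pi))$. Curves over $K$ are smooth, projective and
geometrically connected.

\subsection{Models of products of curves}

\begin{defi}\label{def:model}
A \emph{model} of a curve $C$ over $K$ is a regular flat projective $R$-scheme
$\fC$ with generic fiber $C$, whose special fiber is a reduced simple normal
crossing divisor with at least two components, any two of which meet in at most
one point. We write $C_v$ for the component corresponding to a vertex $v$ of the
dual graph, and we fix a total order on these vertices.
\end{defi}

Every curve has a model over $k((\pi^{1/e}))$ for all sufficiently divisible $e$.
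This follows from semi-stable reduction: further base change subdivides the edges
of the dual graph, and a smooth special fiber can be blown up at a point.

Let $\fC_1,\dots,\fC_m$ be models, with dual graphs $G_i$ and vertex sets $V_i$.
Give $V_1\times\dots\times V_m$ the product order, and denote its elements by
$\bv=(v_1,\dots,v_m)$. A subset is a \emph{simplex} if it is totally ordered and
its projection to each $V_i$ is a vertex or an edge of $G_i$.

For $v\in V_i$, let $\mathscr I_{i,v}$ be the ideal of the pullback of
$\sum_{v'\geq v}C_{i,v'}$ to $\fC_1\times_R\dots\times_R\fC_m$. The
\emph{product model} $\fX$ is the blow-up of this scheme along the product of all
the ideals $\mathscr I_{i,v}+\mathscr I_{j,w}$ with $i<j$. Let $X_\bv$ be the sum
of the components of its special fiber which map into $\prod_iC_{i,v_i}$. This is
the desingularization of Gross and Schoen~\cite{GS}. Its simplicial description is
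found in the work of Kolb~\cite{Kolb} and Amini~\cite{Amini}; we include a proof
of the facts we use. Divisors on $\fC_i$ and their pullbacks are denoted by the
same letter.

\begin{prop}\label{prop:model}
The scheme $\fX$ is regular, and the following properties hold.
\begin{enumerate}
\item The special fiber of $\fX$ is $\sum_\bv X_\bv$, and
$C_{i,v}=\sum_{\bv:\,v_i=v}X_\bv$ on $\fX$.
\item The intersection $\bigcap_{\bv\in S}X_\bv$ is empty unless $S$ is a simplex.
\item Let $\mathfrak Z$ be a regular flat $R$-scheme with reduced special fiber.
Let $g:\mathfrak Z\to\prod_i\fC_i$ be an $R$-morphism under which all the ideals
$\mathscr I_{i,v}+\mathscr I_{j,w}$ become invertible. Then $g$ lifts to $\fX$,
and $g^*X_\bv$ is the sum of the components of the special fiber of $\mathfrak Z$
which map into $\prod_iC_{i,v_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
Work near a closed point of the special fiber of $\prod_i\fC_i$. After
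renumbering, its first $s$ coordinates are nodes and the others are smooth points.
For $i\leq s$, let $u_i<v_i$ be the ends of the corresponding edge. Choose local
equations $x_i$ of $C_{i,v_i}$ and $y_i$ of $C_{i,u_i}$ with $x_iy_i=\pi$. The
product is then smooth over $R[x_i,y_i]_{i\leq s}/(x_iy_i-\pi)$.

Each $\mathscr I_{i,v}$ is locally $(1)$, $(x_i)$ or $(\pi)$. Hence the only
non-invertible ideals that we blow up are the $(x_i,x_j)$, and $\fX$ is covered by
charts on which the $x_i$ are totally ordered by divisibility. On the chart where
$x_s\mid\dots\mid x_1$, put
\[\xi_0=y_1,\qquad \xi_h=x_h/x_{h+1}\quad(0<h<s),\qquad \xi_s=x_s.\]
This chart is smooth over $R[\xi_0,\dots,\xi_s]/(\xi_0\cdots\xi_s-\pi)$, and
$x_i=\xi_i\cdots\xi_s$, $y_i=\xi_0\cdots\xi_{i-1}$. Thus $\xi_h$ is an equation
of the divisor $X_\bw$ with $w_i=v_i$ for $i\leq h$ and $w_i=u_i$ for $h<i\leq s$.
These $s+1$ vertices form a simplex. Regularity, (1) and (2) follow.

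In (3), the lift exists by the universal property of blowing up. The special fiber
$\sum_\bv g^*X_\bv$ is reduced, so each of its components occurs in exactly one
$g^*X_\bv$, with multiplicity one. The second formula in (1) identifies this $\bv$.
\end{proof}

We apply (3) in two situations.

\smallskip
\noindent $\bullet$ Let $\fD$ be another model, and let $\fY$ be the product model
of $\fD,\fC_1,\dots,\fC_m$, with divisors $Y_{a\bv}$. The projection lifts to
$q:\fY\to\fX$, and
\begin{equation}\label{eq:projection}
q^*X_\bv=\sum_aY_{a\bv}.
\end{equation}

\noindent $\bullet$ Let all the $\fC_i$ be the same model $\fC$. Let each
$g_i:\fC\to\fC$ be either the constant map onto a section, or an automorphism
which preserves the order of the two ends of every edge. Near a node of $\fC$,
every $\mathscr I_{i,v}$ pulls back under $g=(g_1,\dots,g_m)$ to $(1)$, $(x)$ or
$(\pi)$, where $x$ is an equation of the larger component. Near a smooth point it
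pulls back to $(1)$ or $(\pi)$. So $g$ lifts to $\fX$. Denoting also by $g$ the
induced map on vertices, we have
\begin{equation}\label{eq:diagonal}
g^*X_\bv=\sum_{g(v)=\bv}C_v.
\end{equation}

\subsection{Intersection numbers with coefficients}
Let $B$ be a smooth projective variety over $k$. Let
$\cZ\in\CH_{r+s}(\fX\times_kB)$, where cycles are graded by Krull dimension, and
let $L_1,\dots,L_s$ be divisors on $\fX$, at least one of which is supported on
the special fiber. Then $L_1\cdots L_s\cdot\cZ$ is a well-defined class on the
special fiber of $\fX\times B$. We denote its push-forward to $B$ by
\[[L_1\cdots L_s]_\cZ\in A_r(B).\]
This symbol is symmetric and multilinear, and satisfies the projection formula
\cite[Chapter 2 and \S20.1]{Fulton}. It vanishes in the following two cases.
\begin{itemize}
\item[(V1)] The supports of the $L_j\times B$ and of a cycle representing $\cZ$
have no common point.
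\item[(V2)] We have $L_1=X_\bu$, and $L_2$ is a divisor on $\fC_i$ which has
degree zero on $C_{i,u_i}$.
\end{itemize}
Indeed, in the second case $\mathcal O(L_2)|_{X_\bu}$ is pulled back from a line
bundle of degree zero on a smooth curve, so it is algebraically trivial.

\subsection{Harmonic coordinates and weights}
Fix an integer $N\geq1$.

\begin{defi}
A \emph{harmonic coordinate of period $N$} on a graph is a pair $(f,\delta)$.
Here $f$ is an integer function on the vertices, and $\delta(u,v)=-\delta(v,u)$ is
an integer function on the oriented edges. We require that
$\sum_v\delta(u,v)=0$ for every vertex $u$, and that
\[\mu(u,v):=f(u)+\delta(u,v)-f(v)\ \in\ N\Z\]
for every oriented edge. We extend $\delta$ and $\mu$ by zero to all other pairs
of vertices.
\end{defi}

Thus $f$ lifts the values of a harmonic map to $\mathbb R/N\Z$, and $\delta$
records its slopes. Suppose that $(f_i,\delta_i)$ is a harmonic coordinate on
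$G_i$. Write $f_i(\bu)=f_i(u_i)$ and $\delta_i(\bu,\bv)=\delta_i(u_i,v_i)$, and
likewise for $\mu_i$. The divisor $\sum_v\delta_i(u_i,v)C_{i,v}$ has degree zero
on $C_{i,u_i}$. So (V2) and Proposition~\ref{prop:model}(1) give the
\emph{balancing relation}
\begin{equation}\label{eq:balance}
\sum_\bv\delta_i(\bu,\bv)\,[X_\bu X_\bv L_3\cdots L_s]_\cZ=0.
\end{equation}

Now let $m=3$, and fix a harmonic coordinate of period $N$ on each of
$G_1,G_2,G_3$. For $\bu,\bv$ in a simplex and $(i,j,l)$ a cyclic permutation of
$(1,2,3)$, define the following elements of $\Q/N^2\Z$:
\begin{align*}
\alpha_i(\bu,\bv)&:=\Bigl(f_j(\bu)+\tfrac12\delta_j(\bu,\bv)\Bigr)\delta_l(\bu,\bv)
-\mu_j(\bu,\bv)f_l(\bv),\\
\omega(\bu,\bv)&:=\sum_{i=1}^3\delta_i(\bu,\bv)\,\alpha_i(\bu,\bv).
\end{align*}
The cochain $\alpha_i$ is a primitive, modulo periods, of the area form in the
directions $j$ and $l$. We need only the following consequence.

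\begin{prop}\label{prop:weight}
Let $\bu,\bv,\bw$ be vertices of a simplex, not necessarily distinct. Then
$\alpha_i(\bv,\bu)=-\alpha_i(\bu,\bv)$, and
\begin{equation}\label{eq:cone}
\omega(\bu,\bv)=\sum_i\delta_i(\bu,\bv)\,\alpha_i(\bu,\bw)
+\sum_i\delta_i(\bv,\bu)\,\alpha_i(\bv,\bw).
\end{equation}
In particular, $\omega(\bu,\bv)=\omega(\bv,\bu)$.
\end{prop}

\begin{proof}
Write $\delta,\mu$ for the values at $(\bu,\bv)$, and $\delta',\mu'$ for the
values at $(\bv,\bw)$. Each coordinate takes at most two values on a simplex, so
the values at $(\bu,\bw)$ are $\delta+\delta'$ and $\mu+\mu'$. Hence
\begin{align*}
\alpha_i(\bu,\bv)+\alpha_i(\bv,\bw)-\alpha_i(\bu,\bw)
&=(\delta_j-\mu_j)\delta'_l-\tfrac12(\delta_j\delta'_l+\delta'_j\delta_l)
+\mu_j(\delta'_l-\mu'_l)\\
&=\tfrac12(\delta_j\delta'_l-\delta'_j\delta_l),
\end{align*}
because $\mu_j\mu'_l\in N^2\Z$. Taking $\bw=\bu$ gives the antisymmetry. The
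right-hand side is the $i$-th entry of the cross product
$\frac12\,\delta\times\delta'$, which is orthogonal to $\delta$. Multiplying by
$\delta_i$ and summing over $i$ therefore gives \eqref{eq:cone}.
\end{proof}

\section{Proof of Theorem~\ref{thm:invariant}}\label{sec:invariant}

Let $\fX$ be the product model of $\fC_1,\fC_2,\fC_3$. The sum in \eqref{eq:Phi},
taken over the simplices with two elements, defines a homomorphism $\Phi$ on
$\CH_{r+2}(\fX\times B)$. The restriction map
$\CH_{r+2}(\fX\times B)\to\CH_{r+1}(X\times B)$ is surjective, and its kernel is
generated by cycles on the special fiber. So the theorem follows from the next two
lemmas.

\begin{lemma}\label{lem:vertical}
If $\cZ$ is supported on the special fiber, then $\Phi(\cZ)=0$.
\end{lemma}

\begin{proof}
We may assume that $\cZ$ is supported on $X_\bw\times B$ for some $\bw$. By (V1),
$[X_\bu X_\bv]_\cZ$ vanishes unless $\{\bu,\bv,\bw\}$ is a simplex. By
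\eqref{eq:cone}, we get
\[\Phi(\cZ)=\sum_{\bu}\sum_i\Bigl(\sum_\bv\delta_i(\bu,\bv)[X_\bu X_\bv]_\cZ\Bigr)
\otimes\alpha_i(\bu,\bw),\]
where $\bu$ runs over the vertices for which $\{\bu,\bw\}$ is a simplex. Each
inner sum is zero by \eqref{eq:balance}.
\end{proof}

\begin{lemma}\label{lem:family}
Let $D$ be a curve with a model $\fD$, and let
$W\in\CH_{r+2}(D\times X\times B)$. Then $\Phi(W_p)$ is independent of $p\in D(K)$.
\end{lemma}

\begin{proof}
Let $q:\fY\to\fX$ be as in \eqref{eq:projection}, and extend $W$ to a class
$\cW\in\CH_{r+3}(\fY\times B)$. Brackets without a subscript refer to $\cW$.

The closure $P\subset\fD$ of $p$ meets a single component $D_a$ of the special
fiber, transversally. The class $\cZ=q_*(P\cdot\cW)$ extends $W_p$. Let $b$ be a
neighbor of $a$, so that $P-D_b$ has degree zero on $D_a$. Using
\eqref{eq:projection} and (V1), and then (V2), we find
\[[X_\bu X_\bv]_\cZ=[Y_{a\bu}Y_{a\bv}P]=[Y_{a\bu}Y_{a\bv}D_b]
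=\sum_\bw[Y_{a\bu}Y_{a\bv}Y_{b\bw}].\]
Therefore $\Phi(W_p)=\Phi_{a,b}$ for every neighbor $b$ of $a$, where
\[\Phi_{a,b}:=\sum_{\{\bu,\bv\}}\sum_\bw[Y_{a\bu}Y_{a\bv}Y_{b\bw}]
\otimes\omega(\bu,\bv).\]
By Hensel's lemma, every component of the special fiber of $\fD$ meets a section.
Since the dual graph is connected, it remains to prove that
$\Phi_{a,b}=\Phi_{b,a}$ for every edge $\{a,b\}$.

A term of $\Phi_{a,b}$ vanishes unless $\{\bu,\bv,\bw\}$ is a simplex, so we can
apply \eqref{eq:cone} to it. Do the same for $\Phi_{b,a}$, exchanging the letters
$\bu$ and $\bw$. By the antisymmetry of $\alpha_i$, this gives
\[\Phi_{a,b}-\Phi_{b,a}=\sum_{(\bu,\bw)}\sum_iS_i(\bu,\bw)\otimes\alpha_i(\bu,\bw).\]
Here $(\bu,\bw)$ runs over the ordered pairs of vertices, possibly equal, which
lie in a simplex, and
\[S_i(\bu,\bw)=\sum_\bv\delta_i(\bu,\bv)[Y_{a\bu}Y_{b\bw}Y_{a\bv}]
+\sum_\bv\delta_i(\bw,\bv)[Y_{a\bu}Y_{b\bw}Y_{b\bv}].\]

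We show that $S_i(\bu,\bw)=0$. Let $P$ be a section through $D_a$. It does not
meet $D_b$, so (V2) and (V1) give
\[\sum_\bv[Y_{a\bu}Y_{b\bw}Y_{b\bv}]=[Y_{a\bu}Y_{b\bw}D_b]=[Y_{a\bu}Y_{b\bw}P]=0.\]
On a simplex we have $\delta_i(\bu,\bv)=\delta_i(\bu,\bw)+\delta_i(\bw,\bv)$. We
may thus replace $\delta_i(\bw,\bv)$ by $\delta_i(\bu,\bv)$ in the second sum of
$S_i$. Moreover, $[Y_{a\bu}Y_{b\bw}Y_{c\bv}]=0$ for $c\notin\{a,b\}$, by
Proposition~\ref{prop:model}(2). It follows that
\[S_i(\bu,\bw)=\sum_{c,\bv}\delta_i(\bu,\bv)[Y_{a\bu}Y_{c\bv}Y_{b\bw}],\]
which is zero by the balancing relation \eqref{eq:balance} on $\fY$.
\end{proof}

\section{Cyclic covers of the line: Proof of Theorem~\ref{thm:product}}
\label{sec:cyclic}

\subsection{The cycle $\tau$ is torsion}
For $a\in\Z/n\Z$, let $\{a\}\in\{0,\dots,n-1\}$ be its representative. For
$0\leq b,c<n$, we have
\begin{equation}\label{eq:carry}
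\{b\}+\{c-b\}-\{c\}=\begin{cases}n&\text{if }c<b,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:torsion}
We have $n\tau=0$ in $\CH_1(C^3)$.
\end{lemma}

\begin{proof}
Consider the correspondences
$\gamma_a=\mathrm{graph}(\sigma^a)-C\times o$. The class $\Delta_{a,b,c}$ is the
image of the small diagonal under $\gamma_a\otimes\gamma_b\otimes\gamma_c$. It is
unchanged when the same number is added to $a$, $b$ and $c$.

The sum of the graphs of the $\sigma^a$ is the pullback of the diagonal of
$\PP^1$, so it is linearly equivalent to $n(o\times C)+n(C\times o)$. Thus
$\sum_a\gamma_a=n(o\times C)$. Since $\gamma_b$ kills the point $o$, we get
\[\sum_a\Delta_{a,b,c}=n\,[C]\times\gamma_{b*}(o)\times\gamma_{c*}(o)=0.\]
The same holds for the sums over $b$ and over $c$. By \eqref{eq:carry},
\[n\tau=\sum_{b}\{b\}\sum_c\Delta_{0,b,c}+\sum_h\{h\}\sum_b\Delta_{0,b,b+h}
-\sum_c\{c\}\sum_b\Delta_{0,b,c}.\]
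All the inner sums vanish, the middle one because
$\Delta_{0,b,b+h}=\Delta_{-b,0,h}$.
\end{proof}

The cohomology of $C^3$ is torsion-free, so over $\C$ the class $\tau$ is
homologically trivial.

\subsection{The model}
Let $k$ be algebraically closed of characteristic zero, and regard
\eqref{eq:curve} as a curve $C$ over $k((t))$.

\begin{prop}\label{prop:graph}
The curve $C$ has a model over $k[[t]]$ whose dual graph is the complete bipartite
graph on vertices $v_0,\dots,v_{2n-1}$ and $w_s$, $s\in\Z/n\Z$. The automorphism
$\sigma$ extends to this model, fixes each $v_j$ and sends $w_s$ to $w_{s+1}$. The
point $o$ reduces to the component $v_0$.
\end{prop}

\begin{proof}
Blow up $\PP^1_{k[[t]]}$ at the points $x=0,1,\dots,2n-1$ of its special fiber.
The new special fiber consists of a central component $P_*$ and exceptional curves
$P_j$. The function $\eta_j=t/(x-j)$ is a coordinate on $P_j$, and it vanishes on
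all the other components. The right-hand side of \eqref{eq:curve} is
\[\theta=(1-\eta_0)\prod_{j\geq1}(1-\eta_j^n).\]
It restricts to $1$ on $P_*$, to $1-\eta_0$ on $P_0$, and to $1-\eta_j^n$ on $P_j$
for $j\geq1$. Its divisor consists of disjoint sections, which avoid $P_*$ and
have multiplicities $1$, $-1$ or $-n$.

Normalize this surface in the function field of $C$. The cover is \'etale away
from the sections of multiplicity $\pm1$. Near those sections it is obtained by
extracting an $n$-th root of a local equation, so it is smooth over $k[[t]]$. The
normalization is therefore regular, with reduced normal crossing special fiber.
Over $P_*$ lie $n$ disjoint components $w_s$, given by $y=\zeta^s$. Over $P_j$
lies a smooth curve $v_j$, which is connected because it is totally ramified at a
zero of $\theta$. It meets each $w_s$ once. Finally, $o$ lies over the section
$\eta_0=1$.
\end{proof}

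Fix $e\geq1$ and put $\pi=t^{1/e}$. The minimal resolution of the base change is a
model $\fC$ over $k[[\pi]]$, on which $\sigma$ acts. In its dual graph, the edge
$v_jw_s$ is replaced by a chain of $e$ edges, which we call the chain $(j,s)$.
Choose a total order on the vertices which increases along each chain from $v_j$
to $w_s$. Then $\sigma$ preserves the order of the ends of every edge.

\subsection{Evaluation of the invariant}
Put $N=en$. Suppose given integers $\kappa_j$, $\rho_s$ and $\delta(j,s)$, such
that
\[\sum_j\delta(j,s)=0,\qquad \sum_s\delta(j,s)=0,\qquad
\delta(j,s)\equiv\rho_s-\kappa_j\pmod n.\]
They define a harmonic coordinate of period $N$, as follows. The slope along the
chain $(j,s)$, oriented towards $w_s$, is $\delta(j,s)$. The value of $f$ at the
$h$-th vertex of this chain is $e\kappa_j+h\,\delta(j,s)$ for $0\leq h<e$, and
$f(w_s)=e\rho_s$. Then $\mu$ vanishes except on the last edge of each chain, where
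it equals $e(\kappa_j+\delta(j,s)-\rho_s)$.

Let $\mathbf 1_a$ be the indicator function of $a\in\Z/n\Z$. Define two functions
on $\Z/n\Z$, and three vectors indexed by $0\leq j<2n$, by
\begin{gather*}
\lambda=\mathbf 1_{-1}-\mathbf 1_0,\qquad \nu=n\mathbf 1_0-1,\qquad
\beta=(1-2n,1,\dots,1),\\
\beta'=(0,1,-1,0,\dots,0),\qquad \beta''=(0,1,0,-1,0,\dots,0).
\end{gather*}
All five have sum zero. On the three factors of $C^3$ we take the following
harmonic coordinates:
\[
\begin{array}{c|ccc}
&\kappa_j&\rho_s&\delta(j,s)\\ \hline
\text{first factor}&0&\lambda(s)&\beta_j\,\lambda(s)\\
\text{second factor}&\beta'_j&0&\beta'_j\,\nu(s)\\
\text{third factor}&\beta''_j&0&\beta''_j\,\nu(s)
\end{array}
\]
Note that $f_1,f_2,f_3$ all vanish at $v_0$.

\begin{prop}\label{prop:value}
Let $B$ be a smooth projective variety over $k$, and let $z\in\CH_r(B)$. Then
\[\Phi(\tau\times z)=-z\otimes N^2/n.\]
\end{prop}

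\begin{proof}
Let $g=(g_1,g_2,g_3)$ be as in \eqref{eq:diagonal}, with at least one $g_i$
non-constant. The cycle $g_*[\fC]\times z$ extends $g_*[C]\times z$. By
\eqref{eq:diagonal} and the projection formula, we have
\begin{equation}\label{eq:edgesum}
\Phi(g_*[C]\times z)=z\otimes\sum_{\{u,v\}}\omega(g(u),g(v)),
\end{equation}
where the sum is over the edges of the dual graph of $\fC$. Each monomial of
$\omega$ contains one factor $f_i$, $\delta_i$ or $\mu_i$ for each $i=1,2,3$. So
\eqref{eq:edgesum} vanishes if some $g_i$ is the constant map $o$. In
$\Delta_{0,b,c}$, only the term $g=(1,\sigma^b,\sigma^c)$ contributes.

This $g$ sends the chain $(j,s)$ to the chains $(j,s)$, $(j,s+b)$ and $(j,s+c)$ of
the three factors. By the same remark on monomials, the contribution of the chain
is a multiple of $\beta'_j\beta''_j$, so it vanishes for $j\neq1$. For $j=1$, put
$\lambda_1=\lambda(s)$, $\nu_2=\nu(s+b)$ and $\nu_3=\nu(s+c)$. These are the three
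slopes along the chain. Summing the definition of $\alpha_i$ over its $e$ edges
gives
\begin{align*}
\textstyle\sum\alpha_1&=e^2\bigl(1+\tfrac12\nu_2\bigr)\nu_3,\\
\textstyle\sum\alpha_2&=e^2\bigl(1+\tfrac12\nu_3\bigr)\lambda_1
-e^2(1+\nu_3)\lambda_1=-\tfrac12e^2\lambda_1\nu_3,\\
\textstyle\sum\alpha_3&=\tfrac12e^2\lambda_1\nu_2.
\end{align*}
The chain therefore contributes $e^2\lambda_1(1+\frac12\nu_2)\nu_3$. We now sum
over $s$ and over $0\leq c<b<n$. By \eqref{eq:carry}, we get
$\Phi(\tau\times z)=z\otimes e^2I$, with
\[I=\frac1n\sum_{s_1,s_2,s_3\in\Z/n\Z}
\bigl(\{s_2-s_1\}+\{s_3-s_2\}-\{s_3-s_1\}\bigr)\,
\lambda(s_1)\bigl(1+\tfrac12\nu(s_2)\bigr)\nu(s_3).\]
The terms $\{s_2-s_1\}$ and $\{s_3-s_2\}$ contribute zero, since $\nu$ and
$\lambda$ have sum zero. In the last term, the sum over $s_2$ equals $n$. Thus
\[I=-\sum_{s_1,s_3}\{s_3-s_1\}\,\lambda(s_1)\nu(s_3)
=-\sum_{s_1}\lambda(s_1)\Bigl(n\{-s_1\}-\binom n2\Bigr)=-n,\]
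and $e^2I=-N^2/n$.
\end{proof}

The same formula holds for the elliptic curve \eqref{eq:legendre}, with $n=2$ and
$e\geq2$. Its minimal regular model over $k[[t^{1/e}]]$ has as dual graph a cycle
with $N=2e$ vertices $0,\dots,N-1$, and $o$ reduces to the vertex $0$. On each
factor take $f(h)=h$, with slope $1$ around the cycle. The proof of
Lemma~\ref{lem:torsion} gives $\tau=\Delta_{0,1,0}=-\Delta$. By
\eqref{eq:edgesum},
\begin{equation}\label{eq:value2}
\Phi(\tau\times z)=-z\otimes\sum_{h=0}^{N-1}3\bigl(h+\tfrac12\bigr)
=-z\otimes\tfrac32N^2=-z\otimes N^2/2.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:product}}
Write $B_k$ for the given form of $B$ over $k$. By spreading out, the class $z$ is
represented by a cycle on $B_k$. Let $\overline K$ be an algebraic closure of
$k((t))$. The fields $\C$ and $\overline K$ are algebraically closed and have the
cardinality of the continuum, so they are isomorphic over the countable field
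$k(t)$. Hence $\tau\times z$ is algebraically trivial over $\overline K$. It is
then rationally equivalent to a finite sum of differences $W_p-W_{p'}$, each
coming from a family of cycles over a curve.

For a sufficiently divisible $e$, these curves, points and families, and the
rational equivalence, are defined over $k((t^{1/e}))$, and the curves have models
there. Theorem~\ref{thm:invariant} gives $\Phi(\tau\times z)=0$. By
Proposition~\ref{prop:value} or \eqref{eq:value2}, this says that
$z\otimes\frac1n=0$ in $A_r(B_k)\otimes\Q/\Z$.

Let $M$ be the quotient of $A_r(B_k)$ by its torsion. Then
$A_r(B_k)\otimes\Q/\Z=(M\otimes\Q)/M$. So the image of $z$ in $M$ is divisible by
$n$, and the theorem follows. \qed

\section{Infinite torsion: Proof of Theorem~\ref{thm:main}}\label{sec:main}

All varieties in this section are complex. The varieties of
Theorem~\ref{thm:main} have torsion-free cohomology, so torsion classes on them
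automatically lie in the Griffiths group. We will also use that homological and
algebraic equivalence agree for cycles on a surface.

\subsection{Products of curves}\label{sec:curves}
Let $B=E_1\times E_2\times E_3$ be a product of three very general elliptic
curves. We use two known results. The group $\CH^2(B)/\ell$ is infinite for every
prime $\ell$ \cite[Theorem 1.1]{Diaz}. The $\ell$-torsion of $\CH^2(B)$ is finite
\cite[\S18]{MS}.

\begin{lemma}\label{lem:independent}
There are classes $z_1,z_2,\dots\in\Griff^2(B)$ such that a finite sum
$\sum a_iz_i$ lies in $nA^2(B)+A^2(B)_\tors$ only if $n$ divides every $a_i$.
\end{lemma}

\begin{proof}
Algebraically trivial cycles form a divisible group. Hence
$A^2(B)/\ell=\CH^2(B)/\ell$ is infinite, and the $\ell$-torsion of $A^2(B)$ is a
quotient of that of $\CH^2(B)$. So $T=A^2(B)_\tors$ has finite $\ell$-torsion,
which implies that $T/\ell$ is finite.

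The torsion-free group $\Lambda=\Griff^2(B)/T$ is a direct summand of $A^2(B)/T$,
because the quotient is a subgroup of $H^4(B,\Z)$, which is free of finite rank.
It follows that $\Lambda/\ell$ is infinite for every $\ell$. By the Chinese
remainder theorem, we can choose the $z_i$ linearly independent in $\Lambda/\ell$
for all the primes $\ell$ dividing $n$. As $\Lambda$ is torsion-free, they are
then independent modulo $n$.
\end{proof}

Choose $k$ and $t$ for $B$ as in Theorem~\ref{thm:product}, and let $C$ be the
corresponding curve. By Lemma~\ref{lem:torsion}, Theorem~\ref{thm:product} and
Lemma~\ref{lem:independent}, the classes $\tau\times z_i$ form a basis of a free
$\Z/n\Z$-submodule of $\Griff^4(C^3\times B)$. This proves (1). For $n=2$, the
choice \eqref{eq:legendre} gives a product of six elliptic curves.

\subsection{Abelian varieties}
Let $J$ be the Jacobian of $C$, and let $\iota:C\to J$ be the embedding with
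$\iota(o)=0$. Let $\mathcal P$ be the Poincar\'e divisor class on $C\times J$,
normalized to be trivial on $o\times J$. Its pullback to $C\times C$ is
\[\varpi=\text{diagonal}-o\times C-C\times o.\]
Viewing $\mathcal P$ as a correspondence, put
$\widetilde\tau=(\mathcal P^{\otimes3})_*\tau\in\CH^2(J^3)$. Then
$n\widetilde\tau=0$, and the pullback of $\widetilde\tau$ to $C^3$ is
$(\varpi^{\otimes3})_*\tau$.

Applied in one factor, each of $o\times C$ and $C\times o$ factors through the
cycles of the surface $C^2$, so it kills $\Griff^2(C^3)$. Thus
$(\varpi^{\otimes3})_*\tau=\tau$ in $A^2(C^3)$. The $n$-torsion classes
$\widetilde\tau\times z_i$ on $J^3\times B$ therefore pull back to the classes
$\tau\times z_i$. This proves (2).

\subsection{Hypersurfaces}
We use joins, following the inductive construction of Shioda and
Katsura~\cite{SK}. Call a class on a product of projective hypersurfaces
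\emph{primitive} if, for each factor, its push-forward under the inclusion of that
factor into its projective space vanishes modulo algebraic equivalence.

\begin{lemma}\label{lem:join}
Let $V=\{F=0\}\subset\PP^a$ and $V'=\{F'=0\}\subset\PP^b$ be smooth hypersurfaces
of degree $d$, with $a,b\geq2$. Let $H=\{F+F'=0\}\subset\PP^{a+b+1}$, and let $T$
be a product of smooth hypersurfaces, possibly empty. There is a correspondence
\[\Psi:A_r(V\times V'\times T)\longrightarrow A_{r+1}(H\times T)\]
which preserves primitive classes, and such that $dz=0$ for every primitive $z$
with $\Psi(z)=0$.
\end{lemma}

\begin{proof}
We omit the factor $T$ from the notation. Let $\mathbf P$ be the blow-up of
$\PP^{a+b+1}$ along $\PP^a\sqcup\PP^b$. It is a $\PP^1$-bundle over
$\PP^a\times\PP^b$, and its exceptional divisors are two sections. The smooth
hypersurface $H$ meets $\PP^a$ and $\PP^b$ transversally. So its preimage
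$\widetilde H\subset\mathbf P$ is the blow-up $\rho:\widetilde H\to H$ along
$V\sqcup V'$, with exceptional divisors $V\times\PP^b$ and $\PP^a\times V'$.

Let $p:L\to V\times V'$ be the restriction of the $\PP^1$-bundle. It is a divisor
in $\widetilde H$; denote the inclusion by $j$. Put $\Psi=\rho_*j_*p^*$. Let $z$
be primitive. The push-forward of $p^*z$ to $\mathbf P$ is the pullback of the
push-forward of $z$ to $\PP^a\times\PP^b$, which is zero. Since $\Psi$ also
commutes with push-forwards in $T$, the class $\Psi(z)$ is primitive.

On a fiber of $p$, the normal bundle of $L$ in $\mathbf P$ is trivial, and
$\mathcal O(\widetilde H)$ has degree $d$. So the normal bundle of $L$ in
$\widetilde H$ has degree $-d$ on the fibers. The class $y=j_*p^*z$ thus satisfies
\[p_*j^*y=-dz.\]
Now $L$ meets each exceptional divisor transversally, along a section of $p$. The
restrictions of $y$ to these divisors are therefore the push-forwards of $z$ to
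$V\times\PP^b$ and to $\PP^a\times V'$, and both vanish. By the blow-up and
projective bundle formulas, a class which vanishes on the exceptional divisors and
is killed by $\rho_*$ is zero \cite[\S6.7]{Fulton}. These formulas are given by
correspondences~\cite{Manin}, so they hold modulo algebraic equivalence. Hence
$\Psi(z)=0$ implies $y=0$, and then $dz=0$.
\end{proof}

\begin{prop}\label{prop:six}
Let $D_i=\{F_i=0\}$, $1\leq i\leq6$, be smooth plane curves of degree $d$, and let
$H=\{F_1+\dots+F_6=0\}\subset\PP^{17}$. There is a correspondence
$\Psi:A_2(D_1\times\dots\times D_6)\to A^9(H)$ with the following property. If
$u\in\Griff^2(D_1\times D_2\times D_3)$ and
$u'\in\Griff^2(D_4\times D_5\times D_6)$ satisfy $\Psi(u\times u')=0$, then
$d^5\,(u\times u')=0$.
\end{prop}

\begin{proof}
For a surface $S$, the group $A_1(\PP^2\times S)=A_1(S)\oplus A_0(S)$ injects into
cohomology. So $u$ and $u'$ are primitive, and hence so is $u\times u'$. Apply
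Lemma~\ref{lem:join} five times, adding one curve at each step. We end with cycles
of dimension $7$ on $H$, which has dimension $16$.
\end{proof}

For $n=2$, apply the proposition to the six plane cubics of
Section~\ref{sec:curves}. Since $3^5$ is odd, $\Psi$ is injective on the span of
the $\tau\times z_i$. This gives the cubic of Theorem~\ref{thm:main}.

For general $n$, we cover the six curves by plane curves of a common degree. Put
$n'=3^{11}n$. Take $C$, $\tau$ and the $z_i$ from Section~\ref{sec:curves}, with
$n'$ in place of $n$. Let $d=n'(2n'-1)+1$, which is prime to $n'$. Substitute
$1/x$ for $x$ in \eqref{eq:curve} and absorb the denominators into $y$. This shows
that $C$ is birational to $y^{n'}=h(x)$, where
\[h(x)=(1-tx)\prod_{j=1}^{2n'-1}\bigl((1-jx)^{n'}-(tx)^{n'}\bigr)\]
is squarefree of degree $d$. The plane curve
\[C':\quad Y^{d-1}Z=Z^dh(X/Z)\]
is smooth of degree $d$. The map $y=(Y/Z)^{2n'-1}$, $x=X/Z$ from $C'$ to $C$ has
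degree $2n'-1$.

In general coordinates, the preimage of a smooth plane curve under the map
$[X:Y:Z]\mapsto[X^m:Y^m:Z^m]$ is smooth, and covers it with degree $m^2$. Use
$m=3$ for $C'$, and $m=d$ for the cubics $E_i$. We get six smooth plane curves
$D_1,\dots,D_6$ of degree $3d$, and a product map
\[g:D_1\times\dots\times D_6\longrightarrow C^3\times B\]
of degree $3^6(2n'-1)^3d^6$. Let $H$ and $\Psi$ be given by
Proposition~\ref{prop:six}.

Let $U\simeq(\Z/n'\Z)^{\oplus\infty}$ be the span of the $\tau\times z_i$. Every
$u\in U$ has the form $\tau\times z$ with $z\in\Griff^2(B)$, so $g^*u$ is an
exterior product of two homologically trivial classes. If $\Psi(g^*u)=0$, then
$(3d)^5g^*u=0$. Push forward by $g$, and recall that $d$ and $2n'-1$ are prime to
$n'$. We get $3^{11}u=0$, that is, $u\in nU$.

The group $Q=\Psi(g^*U)\subset\Griff^9(H)$ therefore surjects onto
$U/nU\simeq(\Z/n\Z)^{\oplus\infty}$. It has finite exponent, so it is a direct sum
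of cyclic groups of prime power order. For every prime power dividing $n$,
infinitely many of these summands must have order divisible by it. Hence $Q$
contains $(\Z/n\Z)^{\oplus\infty}$. This proves (3), and completes the proof of
Theorem~\ref{thm:main}. \qed

\begin{remark}
The intermediate Jacobians form an ideal of square zero in Deligne
cohomology~\cite{EV}. So an exterior product of two homologically trivial cycles
has trivial Abel--Jacobi invariant, and so does its image under a correspondence.
All the classes constructed in this section are of this form.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alexandrou} T. Alexandrou, \emph{Torsion in Griffiths groups},
arXiv:2303.04083.

\bibitem{Amini} O. Amini, \emph{The combinatorial Chow ring of products of
graphs}, arXiv preprint, 2016.

\bibitem{ACM} O. Amini, D. Corey and L. Monin, \emph{Tropical Abel--Jacobi
theory}, arXiv preprint, 2025.

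\bibitem{CEL} D. Corey, J. Ellenberg and W. Li, \emph{The Ceresa class: tropical,
topological, and algebraic}, arXiv:2009.10824.

\bibitem{Diaz} H. A. Diaz, \emph{Non-divisible cycles on products of very general
Abelian varieties}, J. Algebraic Geom. \textbf{30} (2021); arXiv:1806.09195. See
also arXiv:1707.00220.

\bibitem{EV} H. Esnault and E. Viehweg, \emph{Deligne--Beilinson cohomology}, in:
Beilinson's conjectures on special values of $L$-functions, Academic Press, 1988,
43--91.

\bibitem{Fulton} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{GS} B. H. Gross and C. Schoen, \emph{The modified diagonal cycle on the
triple product of a pointed curve}, Ann. Inst. Fourier \textbf{45} (1995),
649--679.

\bibitem{Kolb} J. Kolb, \emph{A simplicial calculus for local intersection numbers
at non-archimedian places on products of semi-stable curves}, Abh. Math. Semin.
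Univ. Hambg. \textbf{86} (2016).

\bibitem{Manin} Yu. I. Manin, \emph{Correspondences, motifs and monoidal
transformations}, Math. USSR-Sb. \textbf{6} (1968), 439--470.

\bibitem{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of
Severi--Brauer varieties and the norm residue homomorphism}, Math. USSR-Izv.
\textbf{21} (1983), 307--340.

\bibitem{Ritter} C. Ritter, \emph{The Ceresa period from tropical homology},
arXiv:2405.07402.

\bibitem{Sch92} C. Schoen, \emph{Some examples of torsion in the Griffiths group},
Math. Ann. \textbf{293} (1992), 651--679.

\bibitem{Sch00} C. Schoen, \emph{On certain exterior product maps of Chow groups},
Math. Res. Lett. \textbf{7} (2000), 177--194.

\bibitem{Schreieder} S. Schreieder, \emph{Infinite torsion in Griffiths groups},
J. Eur. Math. Soc. \textbf{27} (2025), 2571--2601.

\bibitem{SK} T. Shioda and T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math.
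J. \textbf{31} (1979), 97--115.

\bibitem{SS} A. Shnidman and N. Sweeting, \emph{Nonvanishing of modified diagonal
classes via semistable reduction}, arXiv:2612.00336.

\bibitem{Totaro} B. Totaro, \emph{Complex varieties with infinite Chow groups
modulo 2}, Ann. of Math. \textbf{183} (2016), 363--375.

\bibitem{Zharkov} I. Zharkov, \emph{$C$ is not equivalent to $C^-$ in its
Jacobian: a tropical point of view}, Int. Math. Res. Not. (2015); arXiv:1305.4595.

\end{thebibliography}

\end{document}
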